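# G-functions of order two beyond any bounded number of accessory parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fresán, Lam and Qin proved that some $G$-functions of order two are not polynomials in algebraic pullbacks of hypergeometric series. We show that this failure persists when both the list of functions and the list of operations are greatly enlarged. For every $N$ we give an explicit $G$-function of order two, with integer coefficients, that cannot be obtained from solutions of linear differential equations with at most $N$ accessory parameters. These equations may have any order and any singularities. The permitted operations are algebraic operations, arbitrary composition, implicit functions, differentiation and integration. The case $N=0$ already includes all hypergeometric and all rigid equations.

## 1. Introduction

### 1.1. Known results

The *order* of a $G$-function is the least order of a nonzero linear differential operator over $\overline{\mathbb Q}(z)$ annihilating it. Following Siegel's question on $E$-functions, Fischler and Rivoal [FR] asked whether every $G$-function is a polynomial in functions $\mu(z)\,{}_{p+1}F_p(\lambda(z))$, with rational parameters and algebraic $\lambda,\mu$.

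- Krammer [Kr] disproved Dwork's conjecture that the order-two case reduces to a single ${}_2F_1$. Bouw and Möller [BM] gave further counterexamples. Van Hoeij, van Straten and Zudilin [HSZ] found a family of order-two series with integer coefficients, and gave evidence that they are not of ${}_2F_1$ type.
- Dreyfus and Rivoal [DR] answered the question negatively for rational $\lambda$ of bounded degree. Their Question 3 asks about the version with rational expressions, complex parameters and arbitrary algebraic $\lambda$.
- Fresán, Lam and Qin [FLQ, Theorem 1.1.3] answered the question of [FR] negatively, with examples of order two. They also studied the local systems of Lam and Litt [LL], which are attached to an elliptic curve with a point of order $m$. If $\phi(m)/2$ is odd and at least $3$, they show that all but finitely many are counterexamples [FLQ, Theorem 5.3.1]. That proof uses known cases of the André–Pink–Zannier conjecture.

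The theorems of [FLQ] are the strongest previous results known to me.

### 1.2. Accessory parameters and closed forms

Let $\mathcal E$ be a differential module over the function field of a smooth projective complex curve $X$ of genus $g$. Put
$$h(\mathcal E)=\dim H^1_{\rm dR}(X,j_{!*}\mathcal E),$$
where $j_{!*}$ is the middle extension. This number is additive on direct sums and invariant under direct image by finite maps. If $\mathcal E$ is self-dual and regular singular, with local system $\mathbb E$ and local monodromies $\gamma_p$, the Euler–Poincaré formula [K1, §2.9] gives
$$h(\mathcal E)=2\dim H^0(\mathbb E)+(2g-2)\operatorname{rk}\mathbb E+\sum_{p\in X}\operatorname{rk}(\gamma_p-1).\tag{1}$$

For an irreducible module $M$ over $\mathbb C(z)$, regular or not, the *number of accessory parameters* is
$$\operatorname{acc}(M)=\tfrac12h(\operatorname{End}M)=1-\tfrac12\operatorname{rig}(M),$$
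where $\operatorname{rig}$ is Katz's index of rigidity [K2, BE]. Call a nonzero operator over $\mathbb C(z)$ *$N$-admissible* if all its composition factors have $\operatorname{acc}\le N$.

Rigid operators are $0$-admissible. So are all first-order operators, and all hypergeometric operators with complex parameters, confluent or not [K1, Chapter 3]. Heun operators are $1$-admissible.

**Definition.** Let $\mathcal C_N$ be the smallest class of holomorphic germs, in any number of variables and at any points, with the following properties. It contains the polynomials and all one-variable germs annihilated by $N$-admissible operators. It is closed under:

1. composition (hence sums and products) and partial differentiation;
2. implicit functions: if $f\in\mathcal C_N$, $f(\mathbf z,g(\mathbf z))=0$, and the last partial derivative of $f$ is nonzero at the base point, then $g\in\mathcal C_N$;
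3. algebraic operations: a one-variable germ that is algebraic over the field generated by one-variable germs of $\mathcal C_N$ lies in $\mathcal C_N$;
4. integration: if all first partial derivatives of $f$ lie in $\mathcal C_N$, so does $f$.

Write $\mathcal K_N$ for the fraction field of the ring of one-variable germs of $\mathcal C_N$ at the point under consideration.

Near a general point, $\mathcal C_0$ contains every expression allowed in [FR] or in [DR, Question 3]. It also contains Liouvillian functions, elliptic functions, the modular $j$-function, and all compositions and local inverses of these.

### 1.3. New results

Let $p\in\mathbb Q[t][[r]]$ be the unique solution of
$$5p+5rp^3+r^2p^5=(t+3)+(2t+1)r+tr^2,\tag{2}$$
and define polynomials $c_k(t)$ by
$$\sum_{k\ge0}c_k(t)r^k=\frac{1+r}{1+3rp^2+r^2p^4}.\tag{3}$$
For $n\ge4$ put
$$t_n(z)=1+z\prod_{j=n}^{2n-1}(1-jz)^{j+1},\qquad w_n(z)=625z\prod_{j=n}^{2n-1}(1-jz)^{-j},$$
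$$F_n(z)=\sum_{k\ge0}\binom{2k}{k}\,c_k(t_n(z))\,w_n(z)^k .$$

**Theorem A.** *Let $N\ge0$ and $n\ge N+4$. Then $F_n$ is a $G$-function of order two with integer coefficients, and $F_n\notin\mathcal C_N$. More precisely, $F_n$ and $F_n'$ are algebraically independent over $\mathcal K_N$. The same independence holds for every nonzero holomorphic germ of a solution of the minimal equation of $F_n$, at every point.*

The case $N=0$ implies the main theorem of [FLQ] and gives a negative answer to [DR, Question 3]. The order is minimal, because $G$-functions of order one are algebraic. The function must depend on $N$, because every $G$-function lies in some $\mathcal C_N$.

**Corollary.** *Fix integers $d,\nu$ and finitely many linear differential operators over $\mathbb C(z)$. Consider the solutions of these operators, of all hypergeometric and rigid operators, and of all Fuchsian operators of order at most $d$ with at most $\nu$ points of nontrivial monodromy. For large $n$, the function $F_n$ cannot be obtained from these solutions by operations 1–4.*

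Indeed, by (1) the composition factors of the last family have $h(\operatorname{End}M)\le\nu d^2$. So all the operators listed are $N$-admissible for a single $N$.

The next theorem shows that in order two the whole class $\mathcal C_0$ gives nothing beyond Liouvillian functions and pullbacks of the Gauss equation.

**Theorem B.** *Let $F$ be a non-Liouvillian $G$-function of order two. Then either $F$ and $F'$ are algebraically independent over $\mathcal K_0$, or on some disc*
$$F=\mu_1H(\lambda)+\mu_2H'(\lambda),$$
*where $\lambda,\mu_1,\mu_2$ are algebraic and $H$ solves a Gauss equation with rational parameters.*

Finally, let $E:\eta^2=4(x-e_1)(x-e_2)(x-e_3)$ be an elliptic curve over $\overline{\mathbb Q}$ with origin $O$, and let $Q$ be a point of order $m\geq 3$. Choose $f$ with divisor $m(Q)-m(O)$ and a branch $u=f^{1/m}$ near $O$. With $\omega=dx/\eta$, put
$$\Phi_{E,Q}(z)=\sum_{k\ge0}\binom{2k}{k}\frac{\operatorname{Res}_O(x^ku\,\omega)}{\operatorname{Res}_O(u\,\omega)}\,z^k.\tag{4}$$
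These series belong to the Lam–Litt local systems.

**Theorem C.** *Suppose $\phi(m)>2$. For every such pair $(E,Q)$, the series $\Phi_{E,Q}$ is a $G$-function of order two lying in $\mathcal C_1$, and $\Phi_{E,Q},\Phi_{E,Q}'$ are algebraically independent over $\mathcal K_0$. If the projective monodromies of two such series are commensurable (see §2), then a Möbius transformation matches their sets $\{e_1,e_2,e_3,\infty\}$ and their points $x(Q)$.*

So the exceptional set in [FLQ, Theorem 5.3.1] is empty, and the parity condition is unnecessary. Moreover, every four-punctured line over $\overline{\mathbb Q}$ carries infinitely many counterexamples that are inequivalent under all algebraic correspondences.

### 1.4. Method and credits

Section 2 shows that a formula in $\mathcal C_N$ forces an algebraic correspondence with a projective local system having at most $N$ accessory parameters. The use of differential forms follows Ax [Ax] and Blázquez-Sanz, Casale, Freitag and Nagloo [BCFN]; see [JKS] for related non-definability arguments. The Goursat step is adapted from [FJ, FLQ].

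Section 3 bounds the number of accessory parameters from below on a whole commensurability class. In place of the trace field used in [FLQ], the invariant is the set of ratios of local exponents of two Galois-conjugate period maps. Sections 4 and 5 prescribe these ratios by restricting the two-parameter Lam–Litt family to suitable rational curves. Section 6 proves Theorems B and C.

## 2. From formulas to correspondences

A *projective local system* $(X,\rho)$ consists of a smooth connected projective curve $X$ and a representation $\rho:\pi_1(X\setminus S)\to\mathrm{PGL}_2(\mathbb C)$ with $S$ finite. It is taken up to conjugation and enlargement of $S$. A point is *singular* if its local monodromy is nontrivial. If $X$ has genus $g$ and there are $\nu$ singular points, put
$$\operatorname{acc}(X,\rho)=3g-3+\nu .$$
Two projective local systems are *commensurable* if their pullbacks to some common finite, possibly ramified, cover agree.

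**Proposition 2.1.** *Let $L$ be a Fuchsian operator of order two over $\mathbb C(z)$ whose projective monodromy $\rho$ is Zariski dense. Suppose that every $(X',\rho')$ commensurable with $(\mathbb P^1,\rho)$ has $\operatorname{acc}(X',\rho')>N$. Then for every nonzero holomorphic germ $y$ with $Ly=0$, the germs $y,y'$ are algebraically independent over $\mathcal K_N$.*

The rest of this section proves the proposition.

### 2.1. Flat forms

Let $\mathcal O$ be the ring of holomorphic germs at the base point $z_0$ of $y$, with derivation $\partial=d/dz$. Using a tower of Picard–Vessiot extensions, choose a differential field $\mathcal U\supset\mathcal O$ with constants $\mathbb C$ in which every linear system over $\operatorname{Frac}\mathcal O$ has a fundamental matrix. Let $\Omega^1=\Omega^1_{\mathcal U/\mathbb C}$ be the space of abstract Kähler differentials, and let $i_\partial$ be contraction with $\partial$.

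Call a $\mathcal U$-subspace $I\subset\Omega^1$ *integrable* if $i_\partial I=0$ and $dI\subset I\wedge\Omega^1$. The Lie derivative $i_\partial d+di_\partial$ then preserves $I$ and defines a connection on $\Omega^1/I$. Since the constants are $\mathbb C$, differentiating a shortest linear relation gives the following fact.

**(H)** Horizontal elements of $\Omega^1/I$ that are independent over $\mathbb C$ are independent over $\mathcal U$. Hence a horizontal element in the $\mathcal U$-span of horizontal elements lies in their $\mathbb C$-span.

Let $\mathfrak a$ be a finite-dimensional complex Lie algebra. Call $\Theta\in\mathfrak a\otimes_{\mathbb C}\Omega^1$ *flat* if
$$i_\partial\Theta=0,\qquad d\Theta+\tfrac12[\Theta,\Theta]=0.$$
Its components are then horizontal. Its *range* is the smallest subspace $\mathfrak h\subset\mathfrak a$ with $\Theta\in\mathfrak h\otimes\Omega^1$. Taking ranges commutes with linear maps.

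The range is a subalgebra. To see this, write $\Theta=\sum b_i\beta_i$ in a basis $(b_i)$ of $\mathfrak h$. The forms $\beta_i$ are independent over $\mathbb C$, hence over $\mathcal U$ by (H). Modulo $\mathfrak h$, flatness gives $\sum_{i<j}[b_i,b_j]\,\beta_i\wedge\beta_j=0$. Thus $[b_i,b_j]\in\mathfrak h$.

Let $A\in M_d(\mathbb C(z))$, let $x\in\mathcal O$ be nonconstant, and let $Y\in\mathrm{GL}_d(\mathcal U)$ satisfy $\partial Y=(\partial x)A(x)Y$. Then
$$\Theta=Y^{-1}\bigl(dY-A(x)Y\,dx\bigr)\tag{5}$$
is flat. Gauge transformations over $\mathbb C(x)$ do not change it, and another choice of $Y$ conjugates it by a constant matrix.

The field $\mathcal R=\mathbb C(x,Y)$ is a Picard–Vessiot extension of $\mathbb C(x)$ for $d/dx=(\partial x)^{-1}\partial$. Let $G$ be its Galois group, with Lie algebra $\mathfrak g$. Each $b\in\mathfrak g$ defines a $\mathbb C(x)$-derivation $D_b$ with $D_bY=Yb$. Together with $d/dx$, these span the $\mathbb C$-derivations of $\mathcal R$ over $\mathcal R$ [PS, §1.4]. Since $\Theta(d/dx)=0$ and $\Theta(D_b)=b$, *the range of (5) is $\mathfrak g$*.

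Let $I_0$ be the $\mathcal U$-span of the entries of all forms (5), where $A$ is the companion matrix of an $N$-admissible operator and $x\in\mathcal O$ is nonconstant. This subspace is integrable.

Apply (5) to $L$, with $x=z$ and a fundamental matrix $Y_0$, to obtain a form $\Theta_L$. Its trace is the form attached to the first-order Wronskian equation, so it lies in $I_0$. Write its traceless part as
$$\Theta_0=b_1\vartheta_1+b_2\vartheta_2+b_3\vartheta_3,$$
where $b_1,b_2,b_3$ is a basis of $\mathfrak{sl}_2$. The Galois group of $L$ contains $\mathrm{SL}_2$, so $\Theta_0$ is flat with range $\mathfrak{sl}_2$.

### 2.2. Admissible equations

**Lemma 2.2.** *The forms $\vartheta_1,\vartheta_2,\vartheta_3$ are $\mathcal U$-independent modulo $I_0$.*

*Proof.* Suppose not. We construct a system $(X',\rho')$ contradicting the hypothesis of Proposition 2.1.

*Step 1: reduction to one irreducible equation.* By (H), used first modulo $I_0$ and then modulo $0$, there is a nonzero $\ell\in\mathfrak{sl}_2^*$ such that $\ell(\Theta_0)$ is a $\mathbb C$-linear combination of entries of finitely many forms $\Theta_1,\dots,\Theta_r$ defining $I_0$.

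Let $\mathfrak h$ be the range of $(\Theta_0,\dots,\Theta_r)$, with projections $p_0,\dots,p_r$. The map $p_0:\mathfrak h\to\mathfrak{sl}_2$ is onto. It sends $\bigcap_{i\ge1}\ker p_i$ to an ideal contained in $\ker\ell$, hence to zero. So $(p_1,\dots,p_r)$ is injective.

Put each system and its fundamental matrix in block triangular form, with irreducible diagonal blocks. The blocks give surjections $q_j:\mathfrak h\to\mathfrak g_j$ onto the Galois Lie algebras of the composition factors. The ideal $\bigcap_j\ker q_j$ is nilpotent, so $p_0$ kills it.

Suppose $p_0(\ker q_j)=\mathfrak{sl}_2$ for every $j$. Then the iterated bracket of the ideals $\ker q_j$ maps onto $\mathfrak{sl}_2$. This is impossible, because that bracket lies in their intersection. Hence $p_0$ factors through some $q_j$.

We have therefore found a single form (5), attached to an irreducible module $M$ with $\operatorname{acc}(M)\le N$, and a surjection of Lie algebras $\varphi:\mathfrak g\to\mathfrak{sl}_2$, such that
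$$\Theta_0=\varphi(\Theta).$$
We use the notation $x,Y,\mathcal R,G$ for this form.

*Step 2: a summand of $\operatorname{End}M$.* Since $M$ is irreducible, $G$ is reductive. Thus $\mathfrak g=\mathfrak s\oplus\ker\varphi$ for a simple ideal $\mathfrak s\cong\mathfrak{sl}_2$. The stabilizer $G_1$ of $\mathfrak s$ has finite index in $G$. Its fixed field $K_1=\mathbb C(X')$ is finite over $\mathbb C(x)$.

The $G_1$-representation $\mathfrak s$ defines a rank-three submodule $\mathcal E\subset K_1\otimes\operatorname{End}M$, closed under the bracket. The direct image of $\mathcal E$ to $\mathbb C(x)$ corresponds to $\operatorname{Ind}_{G_1}^G\mathfrak s$. This representation is the direct sum of the distinct conjugates of $\mathfrak s$ in $\mathfrak g$, so it is a direct summand of $\mathfrak{gl}_d$. Therefore
$$h(\mathcal E)\le h(\operatorname{End}M)\le2N.\tag{6}$$

*Step 3: $x$ is algebraic in $z$.* Lift $b_i$ to $\tilde b_i\in\mathfrak s$. Let $Z\in\mathrm{GL}_3(\mathcal R)$ be the matrix of the horizontal sections $Y\tilde b_iY^{-1}$ in a $K_1$-basis of $\mathcal E$. Then $dZ/dx=BZ$ with $B\in M_3(K_1)$, and $D_bZ=Z\operatorname{ad}\varphi(b)$ for $b\in\mathfrak g$. Evaluating on these derivations shows that
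$$dZ=BZ\,dx+Z\operatorname{ad}\Theta_0.$$
Likewise, the matrix $Z_0$ of the sections $Y_0b_iY_0^{-1}$ satisfies
$$dZ_0=B_0Z_0\,dz+Z_0\operatorname{ad}\Theta_0,$$
where $B_0\in M_3(\mathbb C(z))$ defines the module $\operatorname{End}^0L$ of traceless endomorphisms. Hence $T=Z_0Z^{-1}$ satisfies
$$dT=B_0T\,dz-TB\,dx.\tag{7}$$

The differentials of the entries of $T$ lie in the span of $dx$ and $dz$. So these entries are algebraic over $\mathbb C(x,z)$.

If $x$ and $z$ were algebraically independent, (7) would give $\partial T/\partial z=B_0T$ at fixed $x$. Specializing $x$ to a general constant would produce an algebraic fundamental matrix for $\operatorname{End}^0L$. This contradicts the density of $\rho$.

So $K_1(z,T)$ is finite over both $K_1$ and $\mathbb C(z)$. Over this field, $T$ is an isomorphism of differential modules $\mathcal E\to\operatorname{End}^0L$, and by construction it preserves brackets.

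*Step 4: counting.* It follows that $\mathcal E$ is regular singular. Its monodromy $\rho'$ takes values in $\operatorname{Aut}(\mathfrak{sl}_2)=\mathrm{PGL}_2(\mathbb C)$ and is commensurable with $\rho$. In particular $\rho'$ is Zariski dense, so it has no nonzero invariants in $\mathfrak{sl}_2$.

Every nontrivial element of $\mathrm{PGL}_2(\mathbb C)$ has a one-dimensional fixed space in $\mathfrak{sl}_2$. Thus (1) gives $h(\mathcal E)=2\operatorname{acc}(X',\rho')$. By (6), $\operatorname{acc}(X',\rho')\le N$, a contradiction. ∎

### 2.3. The operations

Let $f$ be a holomorphic germ at $a\in\mathbb C^d$, with partial derivatives $f_j$. For $\mathbf x\in\mathcal O^d$ with $\mathbf x(z_0)=a$, put
$$\varepsilon(f,\mathbf x)=d(f(\mathbf x))-\sum_jf_j(\mathbf x)\,dx_j\in\Omega^1.$$
The chain rule and the symmetry of second derivatives give $i_\partial\varepsilon(f,\mathbf x)=0$ and
$$d\varepsilon(f,\mathbf x)=-\sum_j\varepsilon(f_j,\mathbf x)\wedge dx_j,\tag{8}$$
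$$\varepsilon(f\circ\mathbf g,\mathbf x)=\varepsilon(f,\mathbf g(\mathbf x))+\sum_jf_j(\mathbf g(\mathbf x))\,\varepsilon(g^{j},\mathbf x),\tag{9}$$
where the $g^j$ are the components of $\mathbf g$.

For a subspace $I\subset\Omega^1$, let $\mathcal T(I)$ be the class of germs $f$ such that $\varepsilon(D^\alpha f,\mathbf x)\in I$ for all $\mathbf x$ and all multi-indices $\alpha\ge0$. It contains the polynomials.

*The class $\mathcal T(I)$ is closed under operations 1–3.* Differentiation is clear. Composition follows from (9), because the derivatives of a composite are polynomials in composites of derivatives.

For an implicit function $g$, apply (9) to $f(\mathbf z,g(\mathbf z))=0$ and solve for $\varepsilon(g,\mathbf x)$. The derivatives of $g$ are rational expressions, regular at the base point, in the functions $(D^\alpha f)(\mathbf z,g)$. So (9) applies to them as well.

For operation 3, note that $\varepsilon(g,x)=0$ when $x$ is constant. When $x$ is nonconstant, $g\mapsto\varepsilon(g,x)\bmod I$ extends to a derivation on the field of meromorphic germs at $a$. Its kernel is relatively algebraically closed. If $g$ is algebraic over the differential field generated by one-variable germs of $\mathcal T(I)$, then so are all its derivatives, and they all lie in this kernel.

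*The class $\mathcal T(I_0)$ contains every solution $f$ of an $N$-admissible operator.* Let $d$ be the order and $\mathbf f=(f,\dots,f^{(d-1)})^{\mathsf T}$. For nonconstant $x$ we have $\mathbf f(x)=Yc$ with $c$ constant. So $\varepsilon(\mathbf f,x)=Y\Theta c$ has entries in $I_0$. Higher derivatives of $f$ lie in $\mathbb C(z,\mathbf f)$, so the derivation above kills them too.

To handle integration, define inductively
$$I_{k+1}=I_k+\operatorname{span}_{\mathcal U}\{\varepsilon(f,\mathbf x):\text{ all }f_j\in\mathcal T(I_k)\}.$$
By (8), each $I_k$ is integrable. The union of the classes $\mathcal T(I_k)$ is closed under all four operations. Hence
$$\mathcal C_N\subset\bigcup_k\mathcal T(I_k).\tag{10}$$

**Lemma 2.3.** *The forms $\vartheta_1,\vartheta_2,\vartheta_3$ are $\mathcal U$-independent modulo every $I_k$.*

*Proof.* The case $k=0$ is Lemma 2.2. Suppose the claim holds for $k$ and fails for $k+1$. By (H), $\ell(\Theta_0)\in I_{k+1}$ for some nonzero $\ell\in\mathfrak{sl}_2^*$.

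By (8), each new generator of $I_{k+1}$ has differential in $I_k\wedge\Omega^1$, and so is horizontal modulo $I_k$. By (H), $\ell(\Theta_0)$ is congruent modulo $I_k$ to a combination of these generators with *constant* coefficients. Therefore $d\,\ell(\Theta_0)\in I_k\wedge\Omega^1$.

On the other hand,
$$d\,\ell(\Theta_0)=-\sum_{i<j}\ell([b_i,b_j])\,\vartheta_i\wedge\vartheta_j .$$
This is nonzero in $\bigwedge^2(\Omega^1/I_k)$, because $[\mathfrak{sl}_2,\mathfrak{sl}_2]=\mathfrak{sl}_2$. We have a contradiction. ∎

*Proof of Proposition 2.1.* Put $I=\bigcup_kI_k$. The derivation
$$\delta:\mathcal U\to\Omega^1/I,\qquad \delta g=dg-(\partial g)\,dz,$$
vanishes on $\mathcal K_N$ by (10). Write $(y,y')^{\mathsf T}=Y_0c$ with $0\ne c\in\mathbb C^2$. Modulo $I$ we have
$$(\delta y,\delta y')^{\mathsf T}=Y_0\Theta_Lc=Y_0\Theta_0c.$$
The map $\mathfrak{sl}_2\to\mathbb C^2$, $b\mapsto bc$, is onto. So $\delta y$ and $\delta y'$ are $\mathcal U$-independent by Lemma 2.3. Applying $\delta$ to a polynomial relation of least degree between $y$ and $y'$ over $\mathcal K_N$ would make them dependent. ∎

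## 3. A lower bound on a commensurability class

A *period map* for $(X,\rho)$ is a nonconstant, holomorphic, $\rho$-equivariant map $\tau$ from the universal cover of $X\setminus S$ to a $\rho$-invariant open round disc in $\mathbb P^1$.

The next lemma collects classical facts. Its uniqueness statement is a case of Deligne's uniqueness of variations of Hodge structure [D2]. We include direct proofs.

**Lemma 3.1.** *Let $\tau$ be a period map for $(X,\rho)$, where $X$ has genus $g$.*

1. *Near each $p\in X$, in a suitable local coordinate $s$ and after a Möbius transformation, either $\tau=s^{\theta(p)}$ with $\theta(p)>0$, or $\tau=\log s$. In the second case put $\theta(p)=0$. The point $p$ is nonsingular if and only if $\theta(p)$ is a positive integer. Under pullback, $\theta$ is multiplied by the ramification index.*
2. *We have*
$$2g-2+\sum_{p\in X}(1-\theta(p))>0.\tag{11}$$
3. *The representation $\rho$ is Zariski dense, and $\tau$ is its only period map.*
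4. *Every system commensurable with $(X,\rho)$ has a period map, and the two period maps agree on a common cover.*

*Proof.* (1) A punctured disc has loops around the puncture of arbitrarily small hyperbolic length. By the Schwarz–Pick lemma, the local monodromy is therefore not hyperbolic.

If it is trivial, $\tau$ extends holomorphically across $p$, with value inside the disc. If it is the rotation of the unit disc by $e^{2\pi i\kappa}$ with $0<\kappa<1$, then $s^{-\kappa}\tau$ is single-valued and $O(|s|^{-\kappa})$, hence holomorphic. If it is the translation of the upper half-plane by $\pm1$, then $e^{2\pi i\tau}$ is single-valued and bounded with winding number $\pm1$, so it has a simple zero. A change of coordinate gives the stated forms, and the other assertions follow.

(2) The pullback of the Poincaré metric has curvature $-1$, cone angles $2\pi\theta(p)$, and cusps where $\theta(p)=0$. By Gauss–Bonnet, the left side of (11) is its area divided by $2\pi$.

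(3) If $\rho$ is not dense, then after passing to a cover it fixes a point of $\mathbb P^1$. Reflecting in the boundary circle if necessary, we may take this point outside the open disc, and move it to $\infty$. Monodromy now multiplies $d\tau$ by constants, and $d\tau$ has order $\theta(p)-1$ at each $p$. Apply the residue theorem to $d\log(d\tau/\beta)$, where $\beta$ is a nonzero rational $1$-form. It gives $\sum_p(\theta(p)-1)=2g-2$, contradicting (11).

Suppose $\tilde\tau\ne\tau$ is another period map, with exponents $\tilde\theta$. The quadratic differential
$$\Psi=\frac{d\tau\,d\tilde\tau}{(\tau-\tilde\tau)^2}$$
is invariant under simultaneous Möbius transformations, so it is single-valued. We claim that it is meromorphic and that $\operatorname{ord}_p\Psi\le\theta(p)+\tilde\theta(p)-2$ for all $p$.

- If the local monodromy is trivial, normalize so that both maps are finite at $p$. The denominator is then bounded, which gives the claim.
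- If it is parabolic, normalize it to be translation by $2\pi i$. Both maps have the form $\log s+\text{holomorphic}$, and the denominator is again bounded.
- If it is elliptic, put its fixed points at $0$ and $\infty$, with $\tau\to0$. If $\tilde\tau\to0$, the denominator is bounded. Otherwise $\chi=1/\tilde\tau\to0$ and $\Psi=-d\tau\,d\chi/(1-\tau\chi)^2$, which gives equality.

Summing over $p$ and using (11) for both maps gives $4g-4<4g-4$, which is absurd.

(4) It suffices to show that a period map descends along a Galois cover. So let $\rho$ be a representation of a fundamental group $\Gamma$. Let $\tau$ be a period map, with disc $D$, for its restriction to a normal subgroup $\Gamma'$ of finite index.

For $\gamma\in\Gamma$, the map $\rho(\gamma)^{-1}\circ\tau\circ\gamma$ is also a period map for $\Gamma'$. By (3) it equals $\tau$. A Zariski dense group preserves at most one circle, since the product of the reflections in two invariant circles would centralize it. Thus the intersecting discs $D$ and $\rho(\gamma)^{-1}D$ have the same boundary, and they coincide. ∎

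For $\sigma\in\operatorname{Aut}(\mathbb C)$, let $\sigma\rho$ be obtained by applying $\sigma$ to matrix entries. This operation preserves singular points and commensurability.

**Proposition 3.2.** *Suppose that $\rho$ and $\sigma\rho$ both have period maps, with exponents $\theta$ and $\theta^\sigma$. Suppose that for each $j=n,\dots,2n-1$ there is a point of $X$ where $(\theta,\theta^\sigma)=(j+1,j)$. Then every $(X',\rho')$ commensurable with $(X,\rho)$ has $\operatorname{acc}(X',\rho')\ge n-3$.*

*Proof.* By Lemma 3.1, both $\rho'$ and $\sigma\rho'$ have period maps. The ratio $\theta/\theta^\sigma$ is unchanged by pullback. So $X'$ has $n$ distinct points $p_j$ where this ratio equals $(j+1)/j$. Let $g$ be the genus of $X'$ and $\nu$ its number of singular points.

If every $p_j$ is singular, then $\nu\ge n$ and the claim follows.

Otherwise, both exponents at some $p_j$ are positive integers. Then $\theta(p_j)$ is a multiple of $j+1$, so $\theta(p_j)\ge n+1$. In (11), singular points contribute at most $1$, nonsingular points at most $0$, and $p_j$ at most $-n$. Hence $2g-2+\nu>n$, and so $3g-3+\nu\ge n$. ∎

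## 4. Rank-two local systems from torsion points

Let $E$ be the complex elliptic curve $\eta^2=P(x)=4\prod_i(x-e_i)$. Let $Q$ have order $m\ge3$, and let $f$ and $\omega$ be as in §1.3. For $\xi\in\mathbb C\setminus\{e_1,e_2,e_3\}$, let $C$ be the smooth projective curve with function field
$$\mathbb C(E)(u,v),\qquad u^m=f,\quad v^2=x-\xi .$$
Adjoining $u$ gives a connected étale cover of $E$ of degree $m$. Adjoining $v$ gives a further double cover, ramified exactly over $x=\xi$. The Galois group of $C\to E$ is $\mu_m\times\mu_2$.

For $k$ prime to $m$, let $V_k\subset H^1(C,\mathbb C)$ be the eigenspace with the same character as $u^k/v$, and put $a_k=x(kQ)$. The divisors $k(Q)-k(O)$ and $(kQ)-(O)$ are linearly equivalent. So there is $u_k\in u^k\,\mathbb C(E)^\times$ whose divisor is the pullback of $(kQ)-(O)$. We take $u_1=u$ and set
$$\alpha_k=u_k\,\omega/v.$$

The divisor of $\alpha_k$ is the pullback of $(kQ)$. A function on $E$ with at most one simple pole is constant, so $\alpha_k$ spans the holomorphic part of $V_k$. Since $\overline{V_k}=V_{-k}$, each $V_k$ has dimension two, and its Hermitian intersection form has signature $(1,1)$. After scaling $u_{-k}$, we have
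$$\alpha_k\alpha_{-k}=\frac{(x-a_k)\,dx^2}{(x-\xi)P(x)}.\tag{12}$$

Now let $P,Q,f,\xi$ depend rationally on a parameter $z$. We work over the open set where these data specialize as above, so that $e_1,e_2,e_3,\xi$ are finite and distinct. The spaces $V_k$ form local systems, with projective monodromies $\rho_k$. If $\sigma\in\operatorname{Aut}(\mathbb C)$ raises $m$-th roots of unity to the $k$-th power, then $\rho_k=\sigma\rho_1$.

The line $\tau_k=[\alpha_k]\in\mathbb P(V_k)$ varies holomorphically in the disc of positive lines. So it is a period map whenever it is nonconstant. For fixed $E$ and varying $\xi$, the local system $V_1$ is the middle convolution studied in [LL].

**Lemma 4.1.** *Locally, $d\tau_k$ is a nowhere-vanishing holomorphic multiple of*
$$W_k=\frac{\xi-a_k}{P(\xi)}\,d\xi+\sum_{i=1}^3\frac{e_i-a_k}{(e_i-\xi)P'(e_i)}\,de_i .\tag{13}$$
*More precisely, the cup product $\langle\nabla\alpha_k,\alpha_{-k}\rangle$ is a nonzero constant times $W_k$, where $\nabla$ is the Gauss–Manin connection.*

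*Proof.* The cup product pairs $V_k$ perfectly with $V_{-k}$, and $\alpha_k$ spans the annihilator of $\alpha_{-k}$. So the second assertion implies the first.

The second is an instance of Rauch's variational formula [Ra]. The class $\nabla_{d/dz}\alpha_k$ is represented by the differential of the second kind obtained by differentiating $\alpha_k$ at fixed $x$. Its poles lie over the moving branch values $b\in\{\xi,e_1,e_2,e_3\}$.

At a point over $b$, the function $s=\sqrt{x-b}$ is a local coordinate. Let $H(s,z)$ be a local primitive of $\alpha_k$. Its derivative at fixed $x$ is
$$-\dot b\,\frac{H_s}{2s}+H_z=-\dot b\,\frac{\alpha_k}{dx}+\text{holomorphic}.$$
By the residue formula for the cup product, $\langle\nabla_{d/dz}\alpha_k,\alpha_{-k}\rangle$ is a nonzero constant times
$$\sum_b\dot b\sum_{p\mapsto b}\operatorname{Res}_p\frac{\alpha_k\alpha_{-k}}{dx}.$$
The map $x:C\to\mathbb P^1$ has degree $4m$. So by (12) this sum equals $4m\,W_k/dz$. ∎

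Suppose $W_1\not\equiv0$. Then $\alpha_1$ and $\nabla_{d/dz}\alpha_1$ are generically independent. By the regularity theorem [D1], the periods of $\alpha_1$ are the solutions of a Fuchsian equation of order two over $\mathbb C(z)$. Its projective monodromy is $\rho_1$, which is Zariski dense by Lemma 3.1. In particular, the equation is irreducible. All this remains true after multiplying the periods by $\xi^{1/2}$, provided $\xi\not\equiv0$.

Take a small circle around $O$, and let $|\xi|$ exceed the maximum of $|x|$ on it. The circle lifts to a closed loop in $C$. Expanding $(x-\xi)^{-1/2}$ binomially gives
$$\oint\alpha_1=2\pi i\,(-\xi)^{-1/2}\operatorname{Res}_O(u\omega)\;\Phi_{E,Q}\!\left(\frac1{4\xi}\right).\tag{14}$$

Let $\iota$ be the involution $-1$ of $E$, and write $\bar u=u\circ\iota$ near $O$. Since $\iota^*\omega=-\omega$, we have
$$\operatorname{Res}_O(x^ku\omega)=\operatorname{Res}_{x=\infty}\Bigl(x^k\,\frac{u-\bar u}{\eta}\,dx\Bigr).$$
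Therefore
$$\sum_{k\ge0}\operatorname{Res}_O(x^ku\omega)\,x^{-k}=-\frac{x(u-\bar u)}{\eta}.\tag{15}$$

## 5. Proof of Theorem A

### 5.1. The family with a point of order five

Take
$$E_t:\ y^2+(1+t)xy+ty=x^3+tx^2,\qquad Q=(0,0),\qquad f=(1+x)y-x^2.$$
With $\eta=2y+(1+t)x+t$, the curve becomes
$$\eta^2=P_t(x)=4x^3+(t^2+6t+1)x^2+2t(1+t)x+t^2.$$
Its discriminant and $j$-invariant are
$$\Delta=t^5(1-11t-t^2),\qquad j_E=\frac{(t^4+12t^3+14t^2-12t+1)^3}{\Delta}.$$

Write a bar for composition with $\iota$. From $y+\bar y=-(1+t)x-t$ and $y\bar y=-x^3-tx^2$ we obtain
$$f\bar f=-x^5,\qquad f+\bar f=-(t+3)x^2-(2t+1)x-t,\qquad f-\bar f=(1+x)\eta.\tag{16}$$
Since $f(-Q)=f(0,-t)=-t\ne0$, the first identity shows that $f$ has divisor $5(Q)-5(O)$. So $Q$ has order five. The tangent at $Q$ is $y=0$, and it meets the curve again at $(-t,0)$. Hence
$$a_1=0,\qquad a_2=-t.$$

### 5.2. The series

In the local parameter $s=x/y$ at $O$, the series $s^2x$, $s^3y$ and $-\omega/ds$ lie in $1+s\mathbb Z[t][[s]]$ [Si, IV.1]. So does $s^5f$. Choose $u=s^{-1}(s^5f)^{1/5}$. Then $\operatorname{Res}_O(u\omega)=-1$, and $u\bar u=-x$ by (16).

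The function $p=-(u+\bar u)$ is a power series in $r=1/x$. We have
$$u^5+\bar u^5=-(p^5+5xp^3+5x^2p),\qquad \frac{u^5-\bar u^5}{u-\bar u}=p^4+3xp^2+x^2.$$
By (16), $p$ satisfies (2), and $x(u-\bar u)/\eta$ equals the right side of (3). Formula (15) now gives
$$c_k(t)=-\operatorname{Res}_O(x^ku\omega).$$

Thus $c_k(t)$ is the coefficient of $s^{2k}$ in $(s^2x)^k(s^5f)^{1/5}(-\omega/ds)$. Since $25^l\binom{1/5}{l}\in\mathbb Z$ for all $l\ge0$, this series has coefficients in $\mathbb Z[t]$ after the substitution $s\mapsto25s$. Hence $625^kc_k(t)\in\mathbb Z[t]$, and $F_n\in1+z\mathbb Z[[z]]$.

Apply §4 with
$$t=t_n(z),\qquad \xi=\frac1{4w_n(z)}.$$
As $z\to0$, we have $t\to1$ and $\xi\to\infty$, and $\Delta(1)=-11\neq0$. By (14), $F_n$ converges near $0$ and equals a nonzero constant times $\xi^{1/2}$ times a period of $\alpha_1$.

### 5.3. The exponents

Fix $j$ with $n\le j\le2n-1$. At $z=1/j$, the function $\xi$ vanishes to order exactly $j$, and $t-1$ vanishes to order exactly $j+1$. Since $\Delta(1)\ne0$ and $P_1(0)=1$, Lemma 4.1 applies at this point. Near $(t,\xi)=(1,0)$, it gives
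$$W_1=\frac{\xi}{P_t(\xi)}\,d\xi+\kappa_1\,dt,\qquad W_2=\frac{\xi+t}{P_t(\xi)}\,d\xi+\kappa_2\,dt,$$
with $\kappa_1,\kappa_2$ holomorphic in $(t,\xi)$ and
$$\kappa_1(1,0)=\sum_i\frac{de_i/dt}{P_t'(e_i)}\bigg|_{t=1}.$$

We claim that $\kappa_1(1,0)\ne0$. The kernel of the linear form $(\dot e_i)\mapsto\sum_i\dot e_i/P'(e_i)$ is spanned by $(1,1,1)$ and $(e_1,e_2,e_3)$. These infinitesimal affine motions preserve the $j$-invariant. But at $t=1$,
$$\frac{j_E'}{j_E}=\frac{21}{2}-\frac{68}{11}=\frac{95}{22}\ne0.$$
This proves the claim.

At $z=1/j$, the two terms of $W_1$ therefore vanish to orders $2j-1$ and $j$. The two terms of $W_2$ vanish to orders $j-1$ and at least $j$. Since $j\ge2$, the forms $d\tau_1$ and $d\tau_2$ vanish to orders exactly $j$ and $j-1$. So both maps are nonconstant, and their exponents at $z=1/j$ are
$$(\theta,\theta^\sigma)=(j+1,\ j),$$
where $\sigma$ squares the fifth roots of unity.

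### 5.4. Conclusion

By §4, $F_n$ satisfies an irreducible Fuchsian equation of order two with Zariski dense projective monodromy $\rho_1$. Since $F_n$ has rational coefficients, linear algebra shows that this equation is defined over $\mathbb Q(z)$. A convergent series with integer coefficients satisfying such an equation is a $G$-function.

By Proposition 3.2, every system commensurable with $\rho_1$ has $\operatorname{acc}\ge n-3>N$. Proposition 2.1 completes the proof. ∎

## 6. Proofs of Theorems B and C

### 6.1. Proof of Theorem B

By the André–Chudnovsky–Katz theorem [An, §3], the minimal operator $L$ of $F$ is Fuchsian with rational exponents. Since $F$ is not Liouvillian, its projective monodromy $\rho$ is Zariski dense.

Suppose that $F,F'$ are algebraically dependent over $\mathcal K_0$. By Proposition 2.1, $\rho$ is commensurable with some $(X',\rho')$ satisfying $3g-3+\nu\le0$. Since $\rho'$ has nonabelian image, $(g,\nu)=(0,3)$. Place the singular points at $0,1,\infty$. The local monodromies of $\rho'$ are quasi-unipotent, because those of $\rho$ are.

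Lift the monodromies at $0$ and $1$ to matrices having $1$ as an eigenvalue. This gives an irreducible rank-two local system whose local eigenvalues are all roots of unity. By the Riemann–Levelt theorem [BH, Theorem 3.5], it is the monodromy of a Gauss equation with rational parameters.

On a common cover, this local system and that of $L$ differ by a character. The square of the character is the ratio of the two determinants, which has finite order. So the local systems become isomorphic on a further finite cover. By the Riemann–Hilbert correspondence [D1], the two equations are gauge equivalent over the function field of that cover. This is the asserted formula. ∎

### 6.2. Proof of Theorem C

Keep $E$ fixed and use $\xi$ as the parameter. Put $S=\{e_1,e_2,e_3,\infty\}$. Since $\phi(m)>2$, we can choose $k$ prime to $m$ with $k\not\equiv\pm1\pmod m$. Then $a_1$ and $a_k$ are distinct points outside $S$.

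For $l\in\{1,k\}$, formula (13) becomes $W_l=(\xi-a_l)\,d\xi/P(\xi)$. So the exponent $\theta_l$ of $\tau_l$ equals $2$ at $a_l$ and $1$ at every other point outside $S$.

By (15), $\Phi_{E,Q}$ is a Hadamard product of two algebraic series over $\overline{\mathbb Q}$. It is therefore a $G$-function, by Eisenstein's theorem. By (14) and §4, it has order two and projective monodromy $\rho_1$, in the coordinate $\xi=1/(4z)$. There are at most four singular points, so (1) shows that $\Phi_{E,Q}\in\mathcal C_1$.

*Step 1: the exponents vanish on $S$.* This is also computed in [LL]. Scale $f$ so that $f\cdot(f\circ\iota)=(x-a_1)^m$. Then $\iota$ lifts to an involution of $C$ by $u\mapsto(x-a_1)/u$ and $v\mapsto v$, and $\iota^*\alpha_1=-\alpha_{-1}$. The pairing $\langle\,\cdot\,,\iota^*\cdot\,\rangle$ is a flat symplectic form on $V_1$. By Lemma 4.1, any two independent periods $y_0,y_1$ of $\alpha_1$ therefore satisfy
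$$d(y_1/y_0)=c\,W_1/y_0^2,\qquad c\in\mathbb C^\times.$$

Near $\xi=e_i$, let $y_0$ be the integral over a lift of a fixed small circle around $(e_i,0)\in E$. It is holomorphic in $\xi$. Its value at $e_i$ is $2\pi i\operatorname{Res}(u\omega/\sqrt{x-e_i})$, which is nonzero. Near $\xi=\infty$, let $y_0$ be the period (14).

In each case $W_1/y_0^2$ has a simple pole. So the local monodromy of $\rho_1$ is parabolic, and so is that of its conjugate $\rho_k$. Thus $\theta_1=\theta_k=0$ on $S$.

*Step 2: a field attached to the commensurability class.* Write $\{\cdot,\cdot\}$ for the Schwarzian derivative. At a point of exponent $\theta$ with local coordinate $s$, we have
$$\{\tau,s\}=\frac{1-\theta^2}{2s^2}+O(s^{-1}).\tag{17}$$
So $q=(\{\tau_1,\xi\}-\{\tau_k,\xi\})\,d\xi^2$ is a rational quadratic differential with double poles at $a_1$ and $a_k$.

Define $w$ locally by $dw^2=q$, and put
$$J=\{\tau_1,w\}=\bigl(\{\tau_1,\xi\}-\{w,\xi\}\bigr)\,d\xi^2/q .$$
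This is a rational function. At a double pole of $q$ we have $\{w,s\}\sim1/(2s^2)$. Hence $J(a_1)=4/3$ and $J(a_k)=-1/3$, and $J$ is nonconstant. Set
$$K=\mathbb C\bigl(J,\{\tau_1,J\},\{\tau_k,J\}\bigr)\subset\mathbb C(\xi).$$

These constructions are independent of the coordinate and commute with pullback. By Lemma 3.1(4), if $(X',\rho')$ is commensurable with $\rho_1$, then $K\subset\mathbb C(X')$ inside the function field of a common cover.

*Step 3: $K=\mathbb C(\xi)$.* By Lüroth's theorem, $K=\mathbb C(\psi)$ for a rational function $\psi$. The chain rule gives $\{\tau_l,\psi\}\in\mathbb C(\psi)$ for $l=1,k$. By (17), the quotient of $\theta_l(p)$ by the ramification index of $\psi$ at $p$ depends only on $\psi(p)$.

Now $a_1$ is the only point where $\theta_1=2\theta_k>0$, and $a_k$ is the only point where $\theta_k=2\theta_1>0$. Each is therefore a whole fibre of $\psi$. Likewise $S$ is a union of fibres. Up to a Möbius transformation,
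$$\psi=\Bigl(\frac{\xi-a_1}{\xi-a_k}\Bigr)^e\qquad\text{with } e\mid4.$$

If $e>1$, the involution fixing $a_1$ and $a_k$ permutes $S$ without fixed points. A Möbius transformation is determined by its action on $S$, and the three double transpositions of $S$ are induced by translation by the nonzero points $R\in E[2]$. So $Q+R=\pm Q$ for such a point $R$. This forces $4Q=O$, contradicting $\phi(m)>2$. Hence $e=1$.

*Step 4: conclusion.* For every commensurable $(X',\rho')$, the map from the common cover to the $\xi$-line now factors through $X'$. Every point of $X'$ above $S$ has exponent zero, so there are at least four singular points. Thus $\operatorname{acc}(X',\rho')\ge1$, and Proposition 2.1 with $N=0$ gives the algebraic independence.

If $(X',\rho')$ comes from a second pair $(E',Q')$, the same argument with the roles exchanged gives $\mathbb C(\xi)=\mathbb C(\xi')$. The resulting Möbius transformation preserves $\theta_1$. It therefore matches the sets $S$, where $\theta_1=0$, and the points $x(Q)$, where $\theta_1=2$. ∎

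A four-point set has only finitely many Möbius symmetries. So for fixed $E$, the torsion points $Q$ give infinitely many commensurability classes, as stated in the introduction.
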